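# Identity Testing for Sums of Low-Degree Fractions

Claude

*Autonomous unpublished manuscript*

**Abstract**

We construct hitting sets of polynomial size, over every field, for sums of arbitrarily many fractions whose numerators and denominators have degree at most a constant $d$. The best earlier bound known to us is quasi-polynomial. The construction is a single substitution in $d+1$ variables which does not depend on the number of summands; no substitution in fewer than $d$ variables has this property. In characteristic zero we obtain polynomial-time black-box identity tests for a class of depth-four circuits of unbounded top fan-in.

## 1 INTRODUCTION

Polynomial identity testing asks whether an algebraic expression is identically zero. Evaluation at a random point answers the question with high probability. The challenge is to replace that point by a small explicit *hitting set*, on which no nonzero expression of the given type vanishes everywhere.

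For sums of products, polynomial bounds have mostly required few summands. They are known for a constant number of products of linear forms (Kayal and Saxena, 2007; Saxena and Seshadhri, 2012) and for three products of polynomials of bounded degree (Peleg and Shpilka, 2021; Garg et al., 2025). Arbitrarily many summands can be handled for powers of linear forms (Bhardwaj et al., 2026), and for powers whose exponent is large compared with their number (Shpilka and Tal, 2026; Kaplan et al., 2026).

We consider the sums

$$f=\frac{P_1}{Q_1}+\dots+\frac{P_s}{Q_s},\qquad \deg P_i,\ \deg Q_i\le d, \tag{1}$$

where $d$ is fixed, while $s$ and the number $n$ of variables are unrestricted. Dutta et al. (2021) meet such sums in the Jacobians of depth-four circuits. They expand the fractions in power series and apply the hitting sets of Forbes (2015), at quasi-polynomial cost. For general $d$ we know of no earlier polynomial-time deterministic test, even when the fractions are given explicitly. We give one that needs only black-box access and works in every characteristic.

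The proof follows the poles of $f$. We take the leading coefficient of $f$ along a pole, then the leading coefficient of that function along one of its own poles, and so on. After at most $d$ steps we reach a single fraction whose degree is bounded independently of $s$ and $n$. This fraction certifies that $f\neq0$, and the certificate survives restriction to an explicit subspace.

Section 2 fixes notation. Section 3 states the restriction theorem and derives the hitting sets. The theorem is proved in Section 4, and Section 5 discusses its limits.

## 2 PRELIMINARIES

Unless stated otherwise, $F$ is an algebraically closed field of any characteristic and $x=(x_1,\dots,x_n)$. A *variety* is an irreducible closed subset $Z$ of $\mathbb A^n$. We write $I(Z)$, $F[Z]$ and $F(Z)$ for its ideal, coordinate ring and function field. Its degree is that of its projective closure. The constants $c$, $c'$ and $h$ below never depend on $n$, $s$ or $F$.

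### 2.1 SUMS OF FRACTIONS

**Definition 2.1 (Height)** A function in $F(Z)$ has *height at most $c$* if it equals $P/Q$ for polynomials of degree at most $c$ with $Q\notin I(Z)$. The $F$-linear span of these functions is $V_c(Z)$. We abbreviate $V_d(\mathbb A^n)$ to $V_d$.

Thus $V_d$ consists of all sums (1), for all $s$. A bounded number of field operations on functions of bounded height gives a function of bounded height. Elements of $V_d$, however, can have arbitrarily large height, and their cancellations can involve arbitrarily many terms.

**Example 2.2** In characteristic zero,

$$\sum_{j=0}^{m-1}\frac1{(x_1+jx_2)(x_1+(j+1)x_2)}-\frac m{x_1(x_1+mx_2)}=0.$$

No nonempty proper subsum vanishes, since it has a pole that occurs in only one of its terms.

### 2.2 GENERIC TUPLES

**Definition 2.3 (Genericity)** A tuple with entries in a field $K\supseteq F$ is *$h$-generic* over $F$ if no nonzero polynomial over $F$ of degree at most $h$ vanishes at it.

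Such tuples are obtained by separating monomials with weights, as in sparse identity testing (cf. Klivans and Spielman, 2001).

**Lemma 2.4** *Let $M=hm^h+1$ and $w_j=\sum_{l=0}^h j^lM^l$. If $z$ is an indeterminate over any field, then $(z^{w_1},\dots,z^{w_m})$ is $h$-generic over that field.*

**Proof:** A monomial of degree at most $h$ is a multiset of at most $h$ indices. It is sent to $z^w$, where the digits of $w$ in base $M$ are the power sums of orders $0,\dots,h$ of the multiset. These integers determine the multiset by Newton's identities. Hence distinct monomials give distinct powers of $z$. ∎

### 2.3 DEGREE BOUNDS

We use three standard facts, valid in every characteristic (Heintz, 1983; Hartshorne, 1977, Theorem I.7.7).

(D1) Every irreducible component of the zero set of polynomials of degrees $d_1,\dots,d_m\ge1$ has degree at most $d_1\cdots d_m$.

(D2) The closure of the image of $Z$ under a linear projection has degree at most $\deg Z$.

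(D3) Let $Q\notin I(Z)$ and let $W$ be a component of $Z\cap\{Q=0\}$. Then $\deg W\le\deg Z\deg Q$. If $Z$ is smooth at the generic point of $W$, the order of $Q$ along $W$ is also at most $\deg Z\deg Q$.

## 3 HITTING SETS

Our main result says that a sufficiently generic affine subspace of dimension $d$ detects every nonzero element of $V_d$.

**Theorem 3.1 (Restriction)** *For every $d\ge1$ there is an integer $h=h(d)\ge d$ with the following property. If the entries of $b_0,\dots,b_d\in K^n$ together form an $h$-generic tuple over $F$, then the substitution*

$$x=b_0+t_1b_1+\dots+t_db_d$$

*defines an injective $F$-linear map $V_d\to K(t_1,\dots,t_d)$.*

The map is well defined because no nonzero polynomial of degree at most $d$ vanishes at $b_0$. Injectivity is proved in Section 4.

Take the $n(d+1)$ entries from Lemma 2.4 and denote the resulting substitution by $G_d(z,t_1,\dots,t_d)$. Its coefficients are $0$ and $1$. For fixed $d$, its degree $\omega$ in $z$ is polynomial in $n$.

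**Corollary 3.2 (Hitting set)** *Fix $d$ and let $F$ be any field. In time polynomial in $n$ and $s$ one can construct at most*

$$(2ds\omega+1)(2ds+1)^d$$

*points such that, for every nonzero sum (1), all the $Q_i$ and $f$ are nonzero at one of these points. If $F$ has at most $2ds\omega$ elements, the points are taken in an extension of logarithmic degree.*

**Proof:** Put $Q=\prod_iQ_i$ and $N=fQ$. Theorem 3.1, applied over the algebraic closure, shows that $(NQ)\circ G_d$ is a nonzero polynomial. Its degree is at most $2ds\omega$ in $z$ and at most $2ds$ in each $t_j$. It is therefore nonzero somewhere on any grid whose sides exceed these degrees by one. Take the image of such a grid under $G_d$. ∎

Over $\mathbb Q$ the points have polynomial bit length. The corollary also yields all linear relations among $s$ given fractions: they form the kernel of the matrix of values at those points where all $s$ fractions are defined.

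**Remark 3.3 (Number of variables)** Let $F$ be infinite and $n\ge d$. No polynomial substitution in $e<d$ variables is defined and injective on $V_d$. To see this, choose $S\subset F$ of size $m$. The $m^d$ fractions $\prod_{i\le d}(x_i-\alpha_i)^{-1}$, $\alpha\in S^d$, are linearly independent. After a fixed substitution they have a common denominator and numerators of degree $O(m)$. They then span a space of dimension $O(m^e)$, which is less than $m^d$ for large $m$.

Products of arbitrarily many factors can be included by the Jacobian method of Beecken et al. (2013) and Agrawal et al. (2016), which is also the reduction used by Dutta et al. (2021).

**Theorem 3.4 (Composition)** *Fix $k$ and $d$, and let $F$ be any field of characteristic zero. Consider the polynomials of degree at most $D$ that can be written as*

$$C=\Phi(R_1T_1,\dots,R_kT_k),$$

*where $\Phi$ is any polynomial over $F$, each $R_a$ lies in $V_d$, and each $T_a$ is a product of any number of nonzero polynomials of degree at most $d$. This class has a hitting set constructible in time polynomial in $n$ and $D$.*

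**Proof:** We use the Jacobian criterion: in characteristic zero, rational functions are algebraically independent if and only if their gradients are linearly independent over the function field.

Let $C\ne0$, put $f_a=R_aT_a$, and number these so that $f_1,\dots,f_m$ is a transcendence basis of $F(f_1,\dots,f_k)$. If $m=0$ then $C$ is constant, so assume $m\ge1$. Writing $T_a=\prod_jQ_{aj}$, we have

$$\frac{\partial_if_a}{T_a}=\partial_iR_a+R_a\sum_j\frac{\partial_iQ_{aj}}{Q_{aj}}\in V_{2d}.$$

Hence some $m\times m$ minor of the Jacobian is $T_1\cdots T_m$ times a nonzero element of $V_{2dk}$. By Theorem 3.1, the Jacobian still has rank $m$ after the substitution $G=G_{2dk}$.

Let $B(z')$ be a $k$-generic $n\times k$ matrix from Lemma 2.4, in a new indeterminate $z'$. Put $\Gamma=G+B(z')u$, where $u=(u_1,\dots,u_k)$. At $u=0$, the Jacobian determinant of $f_1\circ\Gamma,\dots,f_m\circ\Gamma$ in $u_1,\dots,u_m$ is the value at $B(z')$ of a nonzero polynomial of degree $m$ over $F(z,t)$. This value is nonzero, so these $m$ functions are algebraically independent.

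The minimal polynomial of $C$ over $F(f_1,\dots,f_m)$ gives a polynomial relation $\sum_j\psi_j(f_1,\dots,f_m)C^j=0$ with $\psi_0\ne0$. If $C\circ\Gamma$ vanished, so would $\psi_0(f_1\circ\Gamma,\dots,f_m\circ\Gamma)$, which is impossible. Finally, $C\circ\Gamma$ has a constant number of variables and degree polynomial in $n$ and $D$. A grid gives the hitting set. ∎

**Example 3.5** Consider a depth-four circuit, that is, a sum of product gates, whose factors have degree at most $\delta$. Suppose that the gates fall into $k$ classes. Within each class, every gate is obtained from one reference gate by deleting at most $\Delta$ factors and inserting at most $\Delta$ others. The sum of a class has the form $RT$, so Theorem 3.4 applies for constant $k,\delta,\Delta$. Neither the number of gates nor their degree is restricted. Circuits of bounded top fan-in are the case of one gate per class.

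The theorem also covers determinants $\det(E+UW)$ of any size, where $E$ is diagonal and nonsingular, $U$ has a constant number of columns, and all entries have bounded degree. Here $T=\det E$ and $R=\det(1+WE^{-1}U)$.

## 4 CERTIFICATES ALONG FLAGS

We now attach to each nonzero $f\in V_d$ a certificate of bounded degree, and then show that the subspace of Theorem 3.1 preserves it.

### 4.1 FLAGS AND LEADING COEFFICIENTS

We use the valuations along flags that are familiar from the theory of Newton–Okounkov bodies (Lazarsfeld and Mustaţă, 2009), keeping track of degrees.

**Definition 4.1 (Flag)** A *flag of length $r$* consists of

(i) varieties $\mathbb A^n=Z_0\supset Z_1\supset\dots\supset Z_r$, with $Z_j$ of codimension $j$;

(ii) polynomials $g_j\in I(Z_j)$ for $1\le j\le r$;

(iii) an $r\times r$ minor $J$ of the Jacobian of $g_1,\dots,g_r$ such that $J\notin I(Z_r)$.

Its *size* is the largest degree of a $Z_j$ or $g_j$. For $r=0$ we set $J=1$.

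At every point of $Z_j$ where $J\ne0$, the equations $g_1,\dots,g_j$ define a smooth scheme of codimension $j$. They therefore generate $I(Z_j)$ locally. In particular, $Z_j\setminus\{J=0\}$ is smooth, and the local ring of $Z_{j-1}$ along $Z_j$ is a discrete valuation ring with uniformiser $g_j$.

**Definition 4.2 (Leading coefficient)** For nonzero $f\in F(x)$ put $f_0=f$ and

$$v_j=\operatorname{ord}_{Z_j}f_{j-1},\qquad f_j=\big(g_j^{-v_j}f_{j-1}\big)\big|_{Z_j}.$$

We call $f_j$ the leading coefficient of $f_{j-1}$ along $Z_j$. We write $v(f)=(v_1,\dots,v_r)$ and $\operatorname{lc}(f)=f_r$.

Clearly $v$ is additive and $\operatorname{lc}$ is multiplicative on products. Exponent vectors are ordered lexicographically, and $\mathbf 1=(1,\dots,1)$.

**Lemma 4.3** *Let $\mathfrak q\supseteq I(Z_r)$ be a prime ideal with $J\notin\mathfrak q$. Every nonzero polynomial $P$ can be written in $O=F[x]_{\mathfrak q}$ as a finite sum*

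$$P=U g^{v(P)}+\sum_{w>v(P)}A_wg^w,\qquad U,A_w\in O,\quad U|_{Z_r}=\operatorname{lc}(P). \tag{2}$$

**Proof:** Put $P_0=P$. Suppose that $P_{j-1}\in O$ is nonzero in the Noetherian local domain $O/(g_1,\dots,g_{j-1})$. In that domain, write it as $g_j^{v_j}P_j$ with $P_j$ not divisible by $g_j$, and lift $P_j$ to $O$. Then $P_j$ is nonzero on $Z_j$, so this follows Definition 4.2. The error made in $P$ at step $j$ lies in $g_1^{v_1}\cdots g_{j-1}^{v_{j-1}}(g_1,\dots,g_{j-1})$. This ideal is generated by monomials in the $g_i$ with exponents greater than $v(P)$. Take $U=P_r$. ∎

### 4.2 ONE STEP OF THE DESCENT

The first lemma allows us to follow a pole without losing control of degrees.

**Lemma 4.4** *For all $c,r$ there is $c'$ such that the following hold.*

(i) *Given a flag of length $r$ and size at most $c$, let $f\in V_c(Z_r)$ have a pole along a prime divisor $W\not\subseteq\{J=0\}$. Then the flag extends to one of size at most $c'$ with $Z_{r+1}=W$.*

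(ii) *Given a flag of length $r+1$ and size at most $c$, let $f'$ be the leading coefficient along $Z_{r+1}$ of a nonzero $f\in F(Z_r)$. If $f$ has height at most $c$, then $f'$ has height at most $c'$. If $f\in V_c(Z_r)$ has a pole along $Z_{r+1}$, then $f'\in V_{c'}(Z_{r+1})$.*

**Proof:** (i) One of the denominators in the sum vanishes on $W$, so $\deg W\le c^2$ by (D3). Since $F$ is perfect, some set $y$ of $n-r-1$ coordinates is a separating transcendence basis of $F(W)$. For each of the other $r+1$ coordinates $x_i$, let $\Phi_i(y,x_i)$ be its irreducible equation on $W$. Then $\deg\Phi_i\le c^2$ by (D2), and $\partial\Phi_i/\partial x_i$ is nonzero on $W$.

The $r+1$ gradients of the $\Phi_i$ are thus independent over $F(W)$. The $r$ gradients of $g_1,\dots,g_r$ are also independent there, as $J\notin I(W)$. Some $\Phi_i$ has its gradient outside their span, and we take it as $g_{r+1}$.

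(ii) Put $W=Z_{r+1}$. We construct a vector of power series

$$\xi(T)=x+\sum_{l\ge1}\xi_lT^l,$$

with each $\xi_l$ supported on the $r+1$ coordinates used in the minor $J$, such that

$$g_j(\xi(T))=g_j(x)\quad(j\le r),\qquad g_{r+1}(\xi(T))=g_{r+1}(x)+T.$$

Comparing coefficients of $T^l$ gives a linear system for $\xi_l$ with determinant $J$. Its right side is polynomial of degree at most $c$ in $x,\xi_1,\dots,\xi_{l-1}$. By Cramer's rule and induction, each entry of $\xi_l$ is a polynomial divided by a power of $J$, with degree and exponent bounded in terms of $c,r,l$. The same holds for the coefficient of $T^l$ in $P(\xi(T))$ whenever $\deg P\le c$.

Restricting coefficients to $W$ gives a homomorphism $\epsilon:F[x]\to F(W)[[T]]$. The constant term of $\epsilon(P)$ is $P|_W$. Moreover, $\epsilon$ kills $g_1,\dots,g_r$ and sends $g_{r+1}$ to $T$. It therefore induces a map on the local ring of $Z_r$ along $W$, and then an embedding $F(Z_r)\to F(W)((T))$, with

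$$\epsilon(f)=f'\,T^{\operatorname{ord}_Wf}+\text{higher terms}.$$

By (D3), a polynomial of degree at most $c$ that is nonzero on $Z_r$ has order at most $c^2$ along $W$. Its leading coefficient hence has bounded height, which proves the first assertion.

For $P,Q$ of degree at most $c$, the coefficient of any negative power of $T$ in $\epsilon(P/Q)$ is obtained from the coefficients of $\epsilon(P)$ and $\epsilon(Q)$ up to $T^{2c^2}$ by a bounded number of field operations. So it has bounded height, and the second assertion follows by linearity. ∎

If there is no pole to follow, the whole sum collapses to one fraction of bounded height.

**Lemma 4.5** *For every $c$ there is $c'$ with the following property. Let $\deg Z\le c$, and let $J\notin I(Z)$ be a polynomial of degree at most $c$ such that $Z\setminus\{J=0\}$ is smooth. If $f\in V_c(Z)$ has no pole on $Z\setminus\{J=0\}$, then $f$ has height at most $c'$.*

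**Proof:** We may assume $m=\dim Z>0$. Smooth varieties are normal, so $f\in F[Z][1/J]$.

Choose general linear forms $y=(y_1,\dots,y_m)$. They have no common zero on the part at infinity of the projective closure of $Z$, and their differentials are independent on $Z$. Hence the homogeneous coordinate ring of the closure is finite over $F[x_0,y]$, where $x_0$ is the homogenising variable. Also, $F(Z)/F(y)$ is separable of degree $e\le c$. Write $\operatorname{Tr}$ and $\operatorname{Nm}$ for its trace and norm.

Let $P$ be a polynomial of degree at most $a$. By integrality and homogeneity, the $l$-th coefficient of its characteristic polynomial lies in $F[y]$ and has degree at most $la$. Together with the Cayley–Hamilton theorem, this gives

$$\deg\operatorname{Tr}P\le a,\qquad \deg\operatorname{Nm}P\le ea,\qquad \operatorname{Nm}P=PP^*\ \text{ on }Z, \tag{3}$$

for a polynomial $P^*$ of degree at most $(e-1)a$.

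The $F(y)$-span of the monomials of degree at most $j$ grows strictly with $j$ until it is all of $F(Z)$. So there is a basis $\mu_1,\dots,\mu_e$ of monomials of degree less than $e$. Put $\tau_l=\operatorname{Tr}(f\mu_l)$. This is an $F$-linear combination of fractions

$$\operatorname{Tr}(P\mu_lQ^*)/\operatorname{Nm}Q,$$

whose numerators and denominators have degree at most $b=e(c+1)$. Each such fraction has a pole of order at most $b$ along any irreducible polynomial in $F[y]$. Its degree, meaning numerator degree minus denominator degree, is also at most $b$. Both properties are preserved by sums of any length, so they hold for $\tau_l$.

By (3) we have $f\in F[Z][1/\operatorname{Nm}J]$, and hence $\tau_l\in F[y][1/\operatorname{Nm}J]$. It follows that $(\operatorname{Nm}J)^b\tau_l$ is a polynomial of degree at most $b(ec+1)$. Thus $\tau_l$ has bounded height.

Finally, write $f=\sum_j\alpha_j\mu_j$ with $\alpha_j\in F(y)$. The coefficients solve the $e\times e$ system $\sum_j\operatorname{Tr}(\mu_j\mu_l)\alpha_j=\tau_l$, which is nonsingular by separability. Cramer's rule bounds their heights, and hence the height of $f$. ∎

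### 4.3 LENGTH OF THE DESCENT

The bounds above grow at each step, so we need the number of steps to depend on $d$ alone. The next lemma adapts the leading-term argument used to construct Frobenius splittings (Lakshmibai et al., 1998; Brion and Kumar, 2005, Section 1.3).

**Lemma 4.6** *Let $L$ be an algebraically closed field, and let $\gamma_1,\dots,\gamma_r\in L[u_1,\dots,u_r]$ be local coordinates at the origin. Suppose that a polynomial $Q$ is a finite sum*

$$Q=U\gamma^v+\sum_{w>v}A_w\gamma^w$$

*in the local ring at the origin, where $U$ is a unit and all $v_j\ge1$. Then $\deg Q\ge r$.*

**Proof:** First let $L$ have characteristic $p>0$. For local coordinates $y$ define

$$\mathcal C_y\Big(\sum_\alpha a_\alpha y^\alpha\Big)=\sum_\beta a_{p\beta+(p-1)\mathbf 1}^{1/p}\,y^\beta .$$

The map $H\,dy_1\wedge\dots\wedge dy_r\mapsto\mathcal C_y(H)\,dy_1\wedge\dots\wedge dy_r$ is the Cartier operator on top forms. It does not depend on the choice of local coordinates (Brion and Kumar, 2005, Lemma 1.3.6). With the unit $\rho=\det(\partial\gamma/\partial u)^{-1}$, this says that $\mathcal C_\gamma(\rho H)=\rho\,\mathcal C_u(H)$. The same relation holds for the iterates.

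Suppose that $\deg Q<r$. Take $q=p^\nu$ and $H=\gamma^{v-\mathbf 1}Q^{q-1}$. For large $\nu$ this is a polynomial in $u$ of degree less than $r(q-1)$, so $\mathcal C_u^\nu(H)=0$. In the coordinates $\gamma$, however, the least monomial of $\rho H$ has exponent

$$v-\mathbf 1+(q-1)v=q(v-\mathbf 1)+(q-1)\mathbf 1.$$

Hence $\mathcal C_\gamma^\nu(\rho H)\ne0$, a contradiction.

Now suppose there is a counterexample in characteristic zero. Write $U$ and the $A_w$ over a common denominator that is nonzero at the origin. Adjoin to $\mathbb Z$ the coefficients of all polynomials involved. Also adjoin the inverses of the values at the origin of this denominator, of the numerator of $U$, and of $\det(\partial\gamma/\partial u)$. The quotient of the resulting finitely generated ring by a maximal ideal is a finite field. Reduction then gives a counterexample in positive characteristic. ∎

**Lemma 4.7** *If $0\ne f\in V_d$ and all entries of $v(f)$ are negative for a flag of length $r$, then $r\le d$.*

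**Proof:** Suppose $r>d$, and write $f$ as in (1). Let $L$ be the algebraic closure of $F(Z_r)$ and let $\alpha\in L^n$ be the generic point of $Z_r$. Put $\phi(P)=P(\alpha+u)$, where $u$ is a vector of indeterminates in the $r$ coordinates used in $J$ and is zero elsewhere. Since $J(\alpha)\ne0$, the polynomials $\gamma_j=\phi(g_j)$ are local coordinates at the origin.

Apply $\phi$ to (2), with $\mathfrak q=I(Z_r)$. For every nonzero polynomial $P$, we find that $\phi(P)$ has least monomial $\gamma^{v(P)}$. So $\phi$ embeds $F(x)$ in the field of formal series in $\gamma$ with lexicographically well-ordered support in $\mathbb Z^r$, and $\phi(f)$ has least monomial $\gamma^{v(f)}$. This monomial must occur in some $\phi(P_i)/\phi(Q_i)$.

As $\deg\phi(Q_i)\le d<r$, Lemma 4.6 gives an index $j$ with $v_j(Q_i)=0$. Write

$$\phi(Q_i)=\lambda\gamma^{v(Q_i)}(1-\eta),\qquad \lambda\in L\setminus\{0\}.$$

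All exponents in $\eta$ are lexicographically positive and have nonnegative $j$-th entry. Expanding $(1-\eta)^{-1}$ as a geometric series shows that no monomial of $\phi(P_i)/\phi(Q_i)$ has negative $j$-th exponent. This contradicts $v_j(f)<0$. ∎

**Proposition 4.8 (Certificate)** *For every $d$ there is $c$ such that each nonzero $f\in V_d$ has a flag of length at most $d$ and size at most $c$ with the following properties: $\deg J\le c$, the height of $\operatorname{lc}(f)$ is at most $c$, and the height of $\operatorname{lc}(Q)$ is at most $c$ for every nonzero polynomial $Q$ of degree at most $d$.*

**Proof:** Start with the flag of length zero. Suppose we have a flag of length $r$ for which all entries of $v(f)$ are negative. Suppose also that its size and $\deg J$ are at most $c_r$, and that $\operatorname{lc}(f)\in V_{c_r}(Z_r)$, where $c_r$ depends only on $d$ and $r$.

If $\operatorname{lc}(f)$ has a pole on $Z_r\setminus\{J=0\}$, Lemma 4.4 extends the flag along that pole and gives the same situation for $r+1$. By Lemma 4.7 this can happen at most $d$ times. When there is no such pole, Lemma 4.5 bounds the height of $\operatorname{lc}(f)$. The bound for $\operatorname{lc}(Q)$ follows from at most $d$ applications of Lemma 4.4(ii). ∎

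**Example 4.9** In characteristic zero, let $f=\sum_{j=1}^s\big(x_1(x_2+jx_3)\big)^{-1}$. Its leading coefficient along $x_1=0$ is $\sum_j(x_2+jx_3)^{-1}$, whose height grows with $s$. A second step, along $x_2+x_3=0$, gives the constant $1$.

Lemma 4.7 also shows that $1/(x_1\cdots x_{d+1})$ is not a sum of the form (1) for any $s$.

### 4.4 RESTRICTION OF A CERTIFICATE

It remains to show that our subspace meets $Z_r$ transversally at a point where the certificate is nonzero. From now on we may assume that $K$ is algebraically closed.

**Lemma 4.10** *Consider a flag of length $r$ and size at most $c$. Let the entries of $b_0,\dots,b_r\in K^n$ be $h$-generic, with $h\ge(r+1)(2c)^{r+1}$. Then there is a point $a=b_0+\sum_{j=1}^r\tau_jb_j$, with $\tau_j\in K$, such that*

(i) *all polynomials in $I(Z_r)$ vanish at $a$;*

(ii) *no polynomial in $F[x]\setminus I(Z_r)$ of degree at most $c$ vanishes at $a$;*

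(iii) *the matrix $\big(\nabla g_i(a)\cdot b_j\big)_{1\le i,j\le r}$ is invertible.*

**Proof:** We first treat a fully generic subspace. Let $\alpha$ be the generic point of $Z_r$. Take vectors $X_1,\dots,X_r$ and scalars $\theta_1,\dots,\theta_r$ of new indeterminates, and put

$$X_0=\alpha-\sum_j\theta_jX_j,\qquad X=(X_0,\dots,X_r).$$

The field $E=F(X,\theta)$ has transcendence degree $(n-r)+nr+r=n(r+1)$. The matrix $M=(\nabla g_i(\alpha)\cdot X_j)_{1\le i,j\le r}$ is invertible, since the gradients are independent. Hence $t=\theta$ is a nonsingular solution of

$$g_i\Big(X_0+\sum_jt_jX_j\Big)=0,\qquad i=1,\dots,r. \tag{4}$$

It follows that $E$ is algebraic over $F(X)$, and so the $n(r+1)$ entries of $X$ are algebraically independent.

Let $\eta=H(X,\theta)$ be nonzero, where $H$ is a polynomial over $F$ of degree at most $2c(r+1)$. Add the equation $y=H(X,t)$ to (4). The zero set of this system is smooth of dimension $n(r+1)$ at $(X,\theta,\eta)$, so the variety with that generic point is one of its components. By (D1) and (D2), its projection to the coordinates $(X,y)$ is dense in an irreducible hypersurface of degree at most $h$. We obtain a relation

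$$\psi_m(X)\eta^m+\dots+\psi_0(X)=0,\qquad \deg\psi_l\le h, \tag{5}$$

with $\psi_m\ne0$. Also $\psi_0\ne0$, because the equation is irreducible and $\eta\ne0$.

By the extension theorem for places (Lang, 2002, Section VII.3), the homomorphism $F[X]\to K$ given by $X_j\mapsto b_j$ extends to a homomorphism $\pi$ on a valuation ring of $E$, with kernel the maximal ideal. By genericity, $\psi_m(X)$ and $\psi_0(X)$ are units of this ring. So (5) shows that $\eta$ and $\eta^{-1}$ are integral over it, and hence belong to it. Thus $\pi(\eta)$ is defined and nonzero, for all such $\eta$ at once.

Apply this to each $\theta_j$, to $\det M$, and to $P(\alpha)$ for every $P\notin I(Z_r)$ of degree at most $c$. Then $\tau_j=\pi(\theta_j)$ and $a=\pi(\alpha)$ have the required properties. ∎

**Proof of Theorem 3.1:** Take $c$ from Proposition 4.8 and put $h=(d+1)(2c)^{d+1}$. Let $f\ne0$ be as in (1), and let $N=f\prod_iQ_i$. Choose a flag for $f$ by Proposition 4.8, and a point $a$ by Lemma 4.10 applied to $b_0,\dots,b_r$.

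Let $\mathfrak q\subset F[x]$ be the prime ideal of polynomials vanishing at $a$. It contains $I(Z_r)$ but not $J$. Each factor of

$$\operatorname{lc}(N)=\operatorname{lc}(f)\prod_i\operatorname{lc}(Q_i)$$

is a quotient of polynomials of degree at most $c$ that are nonzero on $Z_r$. By Lemma 4.10(ii), none of these polynomials vanishes at $a$. Therefore the coefficient $U$ in the expression (2) for $N$ satisfies $U(a)\ne0$.

Now substitute $x=a+\sum_{j=1}^ru_jb_j$ in that expression. By Lemma 4.10(i) and (iii), the $g_j$ become local coordinates $\gamma_j$ at $u=0$. In these coordinates the monomial $\gamma^{v(N)}$ has coefficient $U(a)\neq0$. So $N$ does not vanish identically on the subspace $b_0+\sum_{j=1}^r t_jb_j$. This is contained in the subspace of the theorem, and hence the image of $f$ is nonzero. ∎

## 5 CONCLUSION

A nonzero sum of fractions of degree at most $d$ has a leading coefficient of bounded height along a flag of length at most $d$, however many terms it has. This reduces identity testing to the avoidance of polynomials of bounded degree. The resulting hitting sets have size $s^{d+1}$ times a polynomial in $n$. The degree of that polynomial grows very quickly with $d$, and we have not tried to optimise it. Theorem 3.1 and Corollary 3.2 hold in every characteristic, whereas Theorem 3.4 is proved only in characteristic zero.

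Our results do not settle the related problem for sums of powers $\sum_i\lambda_iQ_i^e$ of polynomials of bounded degree (Forbes, 2015). In characteristic zero these are limits of elements of $V_d$, being Taylor coefficients of $\sum_i\lambda_i/(1-\varepsilon Q_i)$. Theorem 3.1 cannot extend to such limits, since they span all polynomials and $G_d$ annihilates a nonzero polynomial when $n>d+1$. It remains open whether a substitution of degree polynomial in $n$, $s$ and $e$, in a constant number of variables, suffices for them.
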